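# Every graph has a regular induced subgraph of superlogarithmic order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Erdős, Fajtlowicz and Staton that every graph on $n$ vertices has a regular induced subgraph on $\omega(\log n)$ vertices.

## 1. Introduction

Let $f(n)$ be the largest $k$ such that every $n$-vertex graph has a regular induced subgraph on at least $k$ vertices. Logarithms are to base 2. Cliques and independent sets are regular, so the Erdős–Szekeres bound gives $f(n)\ge\frac12\log n$. Erdős, Fajtlowicz and Staton conjectured that $f(n)/\log n\to\infty$; see [7] and the survey [5].

All previous lower bounds have order $\log n$, although progress on diagonal Ramsey numbers [4] improves the constant. Upper bounds of Bollobás and of Alon, Krivelevich and Sudakov [1] were sharpened by Dyson and McKay [6] to $f(n)\le(\sqrt{2e}+o(1))\sqrt n$. For the random graph the answer is about $n^{2/3}$ [10].

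The conjecture is a question about *$C$-Ramsey graphs*, the $n$-vertex graphs with no clique or independent set of size $C\log n$. Narayanan, Sahasrabudhe and Tomon [14] showed that these graphs induce subgraphs with $n^{2-o(1)}$ different numbers of edges. Kwan and Sudakov improved this to $\Omega(n^2)$ and proved the Erdős–Faudree–Sós conjecture [11, 12]. Kwan, Sah, Sauermann and Sawhney [13] proved the Erdős–McKay conjecture, which prescribes the number of edges exactly. We control every degree exactly.

**Theorem 1.** $f(n)/\log n\to\infty$ as $n\to\infty$.

We do not claim an explicit rate.

### Results used

Besides textbook tools, we use three results.

* **Richness** [13, Lemma 4.4]. For every $C$ there is $\rho_0>0$ such that every large $C$-Ramsey graph on $N$ vertices has an induced subgraph on $n\ge\sqrt N$ vertices with the following property. For each set $Y$ of at least $N^{-\rho_0/2}n$ vertices, at most $\sqrt n$ vertices have at most $\rho_0|Y|$ neighbours, or at most $\rho_0|Y|$ non-neighbours, in $Y$.
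* **Balog–Szemerédi–Gowers** (see [15]). If $\Gamma\ge2$ and a finite subset $T$ of an abelian group has at least $|T|^3/\Gamma$ additive quadruples, then some $T'\subseteq T$ has $|T'|\ge\Gamma^{-O(1)}|T|$ and $|T'+T'|\le\Gamma^{O(1)}|T'|$.
* **Polynomial Freiman–Ruzsa** [9, Theorem 1.1]. In an abelian group killed by $q$, a finite nonempty set $T$ with $|T+T|\le\Gamma|T|$ is covered by $(2\Gamma)^{O(q^3)}$ cosets of a subgroup of order at most $|T|$.

Call a probability measure $\nu$ on the vertex set $V$ of an $n$-vertex graph *diffuse* if all its point masses are at most $n^{\beta-1}$. A vertex $v$ *splits* $\nu$ if $\rho\le\nu(N(v))\le1-\rho$. We work with the following property.

> **(R)** Every diffuse measure is split by all but at most $2\sqrt n$ vertices.

A diffuse measure is a mixture of uniform measures on sets of size $\lfloor n^{1-\beta}\rfloor$. By Markov's inequality, the subgraph supplied by the richness lemma therefore satisfies (R) whenever $\rho\le\rho_0/2$ and $\beta\le\rho_0/3$. Theorem 1 follows by applying the next statement with $K=2C$.

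**Theorem 2.** Fix $K\ge1$ and $\rho,\beta\in(0,1/10]$. For large $n$, every $n$-vertex graph satisfying (R) has a regular induced subgraph on at least $K\log n$ vertices.

From now on the graph satisfies (R), and $\ell=\log n$. Implied constants depend only on $K,\rho,\beta$ and on any subscripts. The notation $o(\cdot)$ refers to $n\to\infty$ with all constants fixed.

### Outline

The regular subgraph has three parts.

* A random *core* $X$ of about $K\ell$ vertices has approximately the right degrees.
* A much smaller set $Z$ consists mostly of blocks of bounded size. Each block is replaced by another tuple that has the same effect on most of $X$ and a chosen effect on the rest. This makes the degrees in $X$ exact (Section 6). Enough freedom remains to make the degrees in $Z$ correct up to a constant (Section 7).
* An absorber $W^*$, prepared in advance (Section 4), removes these last errors.

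Replacing blocks may be unable to change degrees modulo some $q$. Additive combinatorics shows that only $q=2$ can be an obstruction. If it is one, the graph has a low-rank structure, which we use to make the core degrees even beforehand (Section 5).

## 2. Tools

### 2.1 Near-regularity and shattering

**Lemma 3.** Let $\lambda$ be a probability measure on $V$ with rational masses, and let $0<\varepsilon<1/2$. There are a number $p$ and a probability measure $\mu\le8\varepsilon^{-3}\lambda$ such that $|\mu(N(v))-p|\le2\varepsilon$ for all $v\in\operatorname{supp}\mu$.

*Proof.* By duplicating vertices, assume that $\lambda$ is uniform on $[N]$ with $N$ large. Let $A$ be the adjacency matrix. For a unit vector $z\in\mathbb R^N$ put
$$\mu_i=z_i^2,\qquad e(z)=\mu^{\mathsf T}A\mu,\qquad g_i=(A\mu)_i-e(z).$$
The map $\phi(z)_i=z_i\sqrt{1+g_i/2}$ is a continuous odd map of the sphere to itself, and
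$$e(\phi(z))-e(z)\ge\sum_i\mu_ig_i^2-\tfrac14\Big(\sum_i\mu_i|g_i|\Big)^2\ge\tfrac34\sum_i\mu_ig_i^2 .$$

Let $T=\lceil2\varepsilon^{-3}\rceil$ and $r=\lfloor(N-1)/T\rfloor$. The vector with entries $\operatorname{sgn}(z_i)(|z_i|-r^{-1/2})_+$ has at most $r$ nonzero entries. Let $\Psi(z)\in\mathbb R^r$ be its image under an $r\times N$ Vandermonde matrix. Then $\Psi$ is continuous and odd, and it vanishes only if $z_i^2\le1/r$ for all $i$.

By the Borsuk–Ulam theorem, some $z$ has $\Psi(\phi^j(z))=0$ for all $0\le j<T$. Since $0\le e\le1$, one of these iterates has $\sum\mu_ig_i^2\le\varepsilon^3$. Its measure is at most $4\varepsilon^{-3}\lambda$. Condition it on $\{|g_i|\le\varepsilon\}$, which has mass at least $1-\varepsilon$. ∎

The next lemma adapts Pajor's proof of the Sauer–Shelah lemma.

**Lemma 4.** Let $\pi$ be a random binary string in which each bit, given the earlier bits, equals 1 with probability in $[\rho,1-\rho]$. Let $I$ contain each coordinate independently with probability $\rho$. Then every set $\mathcal A$ of strings shatters $I$ with probability at least $\Pr(\pi\in\mathcal A)$.

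*Proof.* Split $\mathcal A$ according to the first bit, and let $s_0,s_1$ be the shattering probabilities of the two sections. By induction,
$$\Pr(\pi\in\mathcal A)\le(1-\rho)\max(s_0,s_1)+\rho\min(s_0,s_1).$$
A set shattered by either section is shattered by $\mathcal A$. A set shattered by both stays shattered when the first coordinate is added. Since $\rho\le1/2$, the shattering probability of $\mathcal A$ is at least the right-hand side. ∎

### 2.2 Modular obstructions

**Lemma 5.** For $q\ge2$ and $\eta>0$ there is $\alpha=\alpha(q,\eta)>0$ such that the following holds for all large $t$ and all $\Lambda$ large in terms of $t$. Let $\xi_1,\dots,\xi_t$ be independent random elements of a finite abelian group killed by $q$. Suppose their sum takes some value with probability at least $1/\Lambda$. Then some $\xi_a$ lies, with probability at least $\Lambda^{-t^{-\alpha}}$, in a single coset of a subgroup of order at most $\Lambda^{1+\eta}$.

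*Proof.* Write $\|\nu\|^2=\sum_x\nu(x)^2$. We first record a standard fact: there is $C=C(q)$ such that, if $\Gamma\ge2$ and $\|\nu*\nu\|^2\ge\|\nu\|^2/\Gamma$, then some subgroup of order at most $\Gamma^C\|\nu\|^{-2}$ has a coset of $\nu$-mass at least $\Gamma^{-C}$.

To see this, let $T$ be the set on which $\nu/\|\nu\|^2\in[(100\Gamma)^{-1},100\Gamma]$. The part of $\nu$ above this range has mass at most $1/(100\Gamma)$. The part below it has squared norm at most $\|\nu\|^2/(100\Gamma)$. By Young's inequality, restricting $\nu$ to $T$ reduces $\|\nu*\nu\|$ by a factor of at most 2. Hence $|T|$ is within a factor $\Gamma^{O(1)}$ of $\|\nu\|^{-2}$, and $T$ has at least $\Gamma^{-O(1)}|T|^3$ additive quadruples. The two additive theorems above give the fact.

Now let $j$ be maximal with $4\cdot2^j\le t$. For a fixed $a$, let $\nu_i$ be the law of a sum of $2^i$ independent copies of $\xi_a-\xi_a'$, where $\xi_a'$ is an independent copy of $\xi_a$. By Fourier inversion and Hölder's inequality, some $a$ has $\|\nu_j\|^2\ge1/\Lambda$.

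Take an integer $u$ so large that $\kappa=2C/u$ satisfies $\kappa\le1/2$ and $(1+\kappa)/(1-\kappa)\le1+\eta$. The norms $\|\nu_i\|$ are nonincreasing, so some $i\in[j-u,j)$ has $\|\nu_{i+1}\|^2\ge\Lambda^{-1/u}\|\nu_i\|^2$. The fact gives a subgroup of order at most $\Lambda^{1+\kappa}$ modulo which $\|\nu_i\|^2\ge\Lambda^{-\kappa}$.

Repeat in the quotient, with $\Lambda^\kappa$ in place of $\Lambda$, for $\lfloor j/u\rfloor$ rounds in all. The resulting subgroup has order at most $\Lambda^{1+\eta}$. Modulo it, some $\nu_i$ has an atom of mass at least $\Lambda^{-\kappa^{\lfloor j/u\rfloor}}$, and hence so does $\xi_a$. ∎

Call a pair $(A,B)$ of vertex sets *$(q,R,c)$-simple* if its adjacency matrix differs, in at most an $n^{-c}$ fraction of entries, from a matrix over $\mathbb Z_q$ whose columns generate a group of order at most $n^R$. The next lemma is an approximate duality argument in the style of [2, 3]; see also [16].

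**Lemma 6.** Fix $q\ge3$ and $R,c>0$. For large $n$, no pair with $|A|,|B|\ge n^{1-\beta/2}$ is $(q,R,c)$-simple.

*Proof.* Suppose otherwise, let $M$ be the matrix over $\mathbb Z_q$, and put $\eta=\min(c,\beta)/10$. We shall shrink $|A||B|$ by a total factor of at most $n^{3\eta}$, so $M$ will always agree with the adjacency matrix on a $1-o(1)$ fraction of entries. Every convex combination of $1$ and $e^{2\pi i/q}$ has modulus at least $1/2$. Thus $|\mathbb E\,e^{2\pi iM(x,y)/q}|\ge1/3$ throughout.

The row group and the column group of $M$ have the same order $g$, and $M$ induces a perfect pairing between them. Let $\xi$ and $\zeta$ be sums of $t$ independent differences of random rows and of random columns, respectively. Two applications of Jensen's inequality give
$$\mathbb E\,e^{2\pi i\langle\xi,\zeta\rangle/q}\ge3^{-4t^2}.$$
By Cauchy–Schwarz and Parseval, the square of the left side is at most $g$ times the product of the collision probabilities of $\xi$ and $\zeta$. If $g\ge n^\eta$, one of these probabilities is therefore at least $g^{-0.6}$.

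By Lemma 5 we can keep a $g^{-t^{-\alpha}}$ fraction of one side so that the new value of $g$ is at most $g^{0.7}$. For a large constant $t$, iteration reaches $g<n^\eta$ at a total cost of at most $n^\eta$. Finally pass to identical rows and identical columns, at cost $n^{2\eta}$. The remaining pair has edge density $o(1)$ or $1-o(1)$, contradicting (R). ∎

**Lemma 7.** Fix $q\ge2$, let $\alpha=\alpha(q,1/2)$, and fix a large $t$, $D\ge1$ and $c>0$. Let $\mathcal F\subseteq V_1\times\dots\times V_t$ have density at least $n^{-D}$, where $V_a\subseteq V$. Suppose that for each $x$ in a nonempty set $A$, the residue $\deg(x,z)\bmod q$ is constant on all but a $2^tn^{-3c}$ fraction of $z\in\mathcal F$. Then, for large $n$, some $V_a$ has a subset $B$ with $|B|\ge n^{-2Dt^{-\alpha}}|V_a|$ such that $(A,B)$ is $(q,4D,c)$-simple.

*Proof.* Sample $\lceil n^{2c}\rceil$ vertices from $A$ with replacement. With probability $1-o(1)$, both of the following hold.

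* Half of the tuples in $\mathcal F$ give the popular residue at every sampled vertex. This is Markov's inequality.
* Every $\mathbb Z_q$-combination of at most $\ell^2$ adjacency columns that vanishes on the sample vanishes on all but an $n^{-c}$ fraction of $A$. The failure probability is at most $(qn)^{\ell^2}e^{-n^c}$.

Apply Lemma 5, with $\Lambda=n^{2D}$, to the columns restricted to the sample. We obtain a set $B$ of the stated size whose restricted columns generate a group of order at most $n^{4D}$. At most $4D\ell$ of these columns generate the group. Express the others in terms of them, and use the same expressions on all of $A$. ∎

### 2.3 Prescribing adjacencies

For a law on $V^t$, the *kernel* at a prefix is the conditional law of the next coordinate.

**Lemma 8.** Let $P$ be a law on $V^t$, where $t(2/\rho)^t\le n^{0.05}$. Mark some prefixes whose kernels are diffuse. Then all but $n^{0.6}$ vertices $w$ have the following property. For every $\pi\in\{0,1\}^t$ there is a law $P'$, with kernels at most $2/\rho$ times those of $P$, such that every $z\in\operatorname{supp}P'$ has $\mathbf 1[w\sim z_a]=\pi_a$ whenever $(z_1,\dots,z_{a-1})$ is marked.

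*Proof.* Fix $w$ and $\pi$. Call all full tuples *winning*. Call a shorter prefix winning if its kernel gives mass at least $\rho/2$ to winning extensions that obey the requirement at that step. If the empty prefix wins, conditioning the kernels gives $P'$.

Call a marked prefix *bad* if $w$ does not split its kernel. A losing prefix that is not bad gives mass at least $\rho/2$ to losing extensions. So if the empty prefix loses, a $P$-random tuple has a bad prefix with probability at least $(\rho/2)^t$. The latter probability does not depend on $\pi$, and by (R) its sum over $w$ is at most $2t\sqrt n$. ∎

Let $t$ be a large constant and let $|V_a|\ge n^{1-\beta/4}$ for all $a$. A family $\mathcal F\subseteq V_1\times\dots\times V_t$ is *spread* if:

* its density is at least $n^{-(\log t)^6}$; and
* for a uniformly random member, each set $I$ of at most $t^{1/4}$ coordinates takes any given values with probability at most $n^{\beta/10}/\prod_{a\in I}|V_a|$.

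A $t$-tuple $y$ *$(E,U)$-controls* a family $\mathcal F$ of $t'$-tuples if the following holds. Prescribe any $t\times t'$ zero-one matrix, and *protect* at most $U$ rows and at most $t'^{1/4}$ columns. Then at least a $(\rho/12)^{tt'}$ fraction of the members of $\mathcal F$ have a common adjacency matrix with $y$, and this matrix agrees with the prescribed one outside at most $E$ unprotected rows and at most $(\log t')^7$ unprotected columns.

**Lemma 9.**

1. Let $\mathcal F$ be spread and $t$ constant. To each sequence of fewer than $t$ vertices one can assign a *forbidden set* of size at most $n^{0.7}$ with the following property. If no $y_a$ is forbidden for $(y_1,\dots,y_{a-1})$, then $y$ $(0,t)$-controls $\mathcal F$.
2. Let $\mathcal G$ be a spread family of $t$-tuples, and fix at most $n^{0.1}$ spread families of bounded arity. With probability $1-o(\ell^{-2})$, a uniformly random $y\in\mathcal G$ $((\log t)^7,t^{1/4})$-controls all of them.

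*Proof.* Call a value of coordinate $a$ *heavy* at a prefix if its conditional probability exceeds $n^{\beta/4}/|V_a|$, and *light* otherwise.

(1) Order the $t'$ coordinates with the protected ones first. At each prefix discard the values of conditional probability below $1/(3|V_a|)$. Among those left, either the light values or the heavy values have mass at least $1/3$. Condition on such a class, and mark the prefix if it is the light class.

Along a path of the new law, the product of the original conditional probabilities, each multiplied by $|V_a|$, is at least $3^{-t'}n^{\beta j/4}$, where $j$ counts heavy steps. Spreadness gives $j\le(\log t')^7$. It also shows that none of the first $t'^{1/4}$ steps is heavy.

Apply Lemma 8 successively to $y_1,\dots,y_t$. The marked kernels stay diffuse. As the forbidden set take the union of the exceptional sets over the boundedly many orderings and prescriptions. The final support contains at least a $(\rho/6)^{tt'}$ fraction of $\mathcal F$. Pass to the most popular adjacency matrix on it.

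(2) For each ordering of the coordinates, two events have polynomially small probability. The first is that some step of $y$ has conditional probability below $n^{-\beta/(20t)}/|V_a|$. The second is that some light value is forbidden, for one of the given families, by the sequence of earlier light values; this has probability at most $tn^{0.8+\beta/2-1}$.

Outside the first event, spreadness again shows that there are at most $(\log t)^7$ heavy steps, none among the first $t^{1/4}$. Outside the second, (1) applies to the light subsequence. Pass to the most popular pattern on the heavy rows. ∎

### 2.4 A balancing process

The *range* of $u\in\mathbb R^t$ is $\max u_a-\min u_a$. Its *sign vector* $s$ equals $1$ on the $\lfloor t/2\rfloor$ largest coordinates, $-1$ on the $\lfloor t/2\rfloor$ smallest, and $0$ on any remaining one.

**Lemma 10.** Let $\eta=\rho/10$ and let $m$ be large. A *step* replaces each $u_a$ by $u_a-b-\eta m's_a+\xi_a$, where $s$ is the current sign vector, $b\in\mathbb R$, $m/2\le m'\le m$ and $|\xi_a|\le m$. We require that $|\xi_a|\le\sqrt m$ apart from at most $m^{-1/5}U$ indices, none among the $U$ largest or the $U$ smallest coordinates, for some $U\le t$. If the initial range is $\Delta_0$, then after $j$ steps the range is at most
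$$(\Delta_0-\eta mj/8)_++O(m\log 2t).$$

*Proof.* Put $\lambda=\eta^2/m$, $\Phi_\pm=\sum_ae^{\pm\lambda u_a}$ and $\Phi=\Phi_+\Phi_-$. Since $\Phi$ is translation invariant, we may take $b=0$ and assume that $0$ is a median of $u$.

The weights $w_a=e^{\lambda u_a}/\Phi_+$ satisfy $\sum w_as_a\ge0$. If $\Phi_+\ge4t$, they satisfy $\sum w_as_a\ge1/2$. The exceptional indices have total weight at most $m^{-1/5}$. Using $e^x\le1+x+x^2$ for $|x|\le1$, a step multiplies $\Phi_+$ by at most
$$1-\tfrac12\eta^3\sum_a w_as_a+5\eta^4 .$$
The symmetric estimate holds for $\Phi_-$. So a step at most doubles $\Phi$, and multiplies it by at most $e^{-\eta^3/8}$ when $\Phi\ge16t^2$. Finally, $e^{\lambda\,\mathrm{range}(u)}\le\Phi\le t^2e^{\lambda\,\mathrm{range}(u)}$. ∎

## 3. Cells

Choose an integer $m$ large in terms of $K,\rho,\beta$, and put
$$\delta=(\log m)^{-2},\qquad R=(\log m)^2,\qquad c=m^{-10},\qquad\Delta=\lceil(\log m)^{3/2}\rceil .$$
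In each of two cases we define a parameter $\gamma$ and $2^\Delta$ disjoint *cells* $\Omega_i$, each of size at least $n^{1-\beta/8}$.

**Case A.** Some set $\Omega$ with $|\Omega|\ge n^{1-\beta/10}$ contains no $(2,R,c)$-simple pair of disjoint sets, both of size at least $n^{-\delta}|\Omega|$. Put $\gamma=1/m$ and partition $\Omega$ equitably into cells.

**Case B.** There is no such $\Omega$. Put $\gamma=m^{-11}$. We find cells and a symmetric $\mathbb F_2$-valued function $M$ on pairs of vertices from different cells. Write $F(x)$ for the row $M(x,\cdot)$, and call a pair *faulty* if $M$ differs from adjacency on it. The following will hold.

* **(B1)** The affine span of $F(\Omega_i)$ has dimension $d_i\le(\log m)^4\ell$.
* **(B2)** Each vertex of a cell forms a faulty pair with at most an $n^{-c/3}$ fraction of each other cell.
* **(B3)** If $A\subseteq\Omega_i$ and $|A|\ge n^{-\gamma^3}|\Omega_i|$, then $F(A)$ has affine dimension greater than $d_i-\gamma\ell/2$.

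Let $u=\lfloor n^{1-2\delta\Delta}\rfloor$. This exceeds $n^{1-\beta/10}$. A *$j$-system* consists of $2^j$ disjoint $u$-sets and a symmetric $M$ with $O_j(n^{-c}u^2)$ faulty pairs, such that the rows from each set have rank at most $jR\ell$.

By induction on $j\le\Delta$, every set of at least $n^{2\delta j}u$ vertices contains a $j$-system. Indeed, take a large simple pair $(A,B)$ in the set. Greedily cover half of $A$, and half of $B$, by disjoint $(j-1)$-systems. By averaging, some system in $A$ and some system in $B$ have faulty density at most $4n^{-c}$ between them. Together they form a $j$-system.

Take a $\Delta$-system and delete the $o(u)$ vertices that lie in more than $n^{-c/2}u$ faulty pairs. While a cell violates (B3), replace it by the violating subset. This happens at most $2(\log m)^4/\gamma$ times per cell, so it costs a factor of at most $n^\gamma$. Since $c=m\gamma$, properties (B1)–(B3) follow.

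**The measure.** In both cases put $\varepsilon=\gamma^{22}$. Apply Lemma 3 to the average of the uniform measures on the cells. Discard the cells of mass below $\varepsilon2^{-\Delta}$ and renormalise. Since $2^\Delta$ exceeds any fixed power of $m$, we obtain $\mu$ and $p$ with
$$\mu(N(v))=p\pm3\varepsilon\ \ (v\in\operatorname{supp}\mu),\qquad\mu(\Omega_i)\le\varepsilon,\qquad\mu(v\mid\Omega_i)=O_m(1/|\Omega_i|).\tag{1}$$
By (R), $\rho/2\le p\le1-\rho/2$.

Finally choose constants $m_1,m_2,B_0,h,L$ in this order, each large in terms of everything before it.

## 4. The absorber

### 4.1 Positions

A *position* is a name for a vertex that will be chosen later from a specified cell. Put $S=\gamma^7\ell$ and $r=\gamma^{-8}$. Create the following positions.

* For each cell $\Omega_i$ and each *index* $a\in[r]$, a *group* of $\lfloor\mu(\Omega_i)S/(rm)\rfloor$ *coarse blocks*, each of $m$ positions in $\Omega_i$.
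* In each of two cells, $\lceil4mK\ell/h\rceil$ *fine blocks*, each of $m_1$ positions.
* In Case B only, $mm_2$ *masks* in each cell.

The *allowance* $B(z)$ is $m^2$ for a coarse position $z$, and $B_0$ for a fine position or a mask. By the choice of $h$, the allowances of the fine positions and masks sum to at most $\varepsilon\ell$. Colour the positions equitably with $T=1/\varepsilon$ colours.

### 4.2 The reservoir

We construct a random sequence $W$ of vertices in $J=\varepsilon^{-3}$ *layers*. Each layer is an induced matching of $\lfloor\gamma^4\ell/J\rfloor$ edges, each with a first and a second end. In Section 4, "edge" means one of these matching edges. We ensure the following.

* **(W1)** All vertices of a layer have the same neighbours in the earlier layers.
* **(W2)** Each vertex splits $\mu$ and every $\mu(\cdot\mid\Omega_i)$, conditioned on any adjacency pattern to the earlier vertices.
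* **(W3)** Given the earlier vertices, each vertex has point probabilities at most $n^{-0.9}$.

To construct a layer, first draw the adjacency pattern of a $\mu$-random vertex to the earlier layers. Let $\nu$ be $\mu$ conditioned on that pattern.

For any sets $Y_1,Y_2$ of $\nu$-mass at least $\varepsilon/2$, we can draw the layer with its first ends in $Y_1$ and its second ends in $Y_2$. Draw each vertex from the appropriate $\nu(\cdot\mid Y_j)$, conditioned on the required adjacencies within the layer. Exclude the vertices that violate (W2), or that fail to split one of the two measures $\nu(\cdot\mid Y_j)$ conditioned on some pattern within the layer. All these measures have point masses at most $n^{\beta/4-1}$, so by (R) at most $n^{0.6}$ vertices are excluded.

For functions $g_1,g_2:V\to[0,1]$, the sets $Y_j=\{g_j\le\mathbb E_\nu g_j+\varepsilon\}$ have mass at least $\varepsilon/2$. By the minimax theorem, some mixture of the procedures above has the following property: the first end, and also the second end, of a uniformly chosen edge of the layer has law within $3\varepsilon$ of $\nu$ in total variation. Use this mixture. Mixing preserves (W3).

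Given the earlier layers, the mean of $\nu$ is $\mu$. So each $v\in\operatorname{supp}\mu$ is adjacent, in conditional expectation, to a $p\pm6\varepsilon$ fraction of the first ends of the next layer. Call $v$ *$W$-typical* if it is adjacent to a $p\pm10\varepsilon$ fraction of all first ends.

By Chebyshev's inequality for martingales, each fixed $v$ is $W$-typical with probability $1-O(\varepsilon)$. The same holds for either end of a random edge. For the earlier layers we use that its conditional law is within $3\varepsilon$ of $\mu$, and for the later layers we condition on the vertex. Thus, with probability at least $1/2$:

* **(W4)** The vertices that are not $W$-typical have $\mu$-mass $O(\varepsilon)$ and meet an $O(\varepsilon)$ fraction of the edges.

### 4.3 Types

Independently of $W$, give each edge an independent, uniformly random *label* consisting of $\lfloor pT\rfloor$ colours. Also give it independently at most one *owner*: a uniformly random coarse position, fine position or mask (if there are masks), each with probability $1/30$. The edge is *private to $z$* if $z$ is its owner and the colour of $z$ is not in its label.

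The *type* of a position $z$ is the following adjacency pattern to $W$. It is adjacent to both ends of an edge if its colour is in the label or the edge is private to $z$. Otherwise it is adjacent to neither end.

If $z$ belongs to $\Omega_i$, let $V_z$ be the set of vertices of $\Omega_i\cap\operatorname{supp}\mu$ having this type. By (W2) and (1),
$$|V_z|\ge n^{-O(\gamma^4)}|\Omega_i|\ge n^{1-\beta/4}.$$
Fine positions and masks are sampled uniformly from their sets $V_z$.

For a group of $t$ coarse positions in $\Omega_i$, we want a law on $\prod V_z$ whose kernels have point masses at most $n^{O(\gamma^4)}/|\Omega_i|$. Every tuple $\mathbf z$ in its support should satisfy
$$\deg(v,\mathbf z)=t\,\mu(N(v)\mid\Omega_i)\pm\ell^{2/3}\tag{2}$$
for all $v$ outside a set of $\mu$-mass at most $\ell^{-3}$.

By Hoeffding's and Markov's inequalities, $t$ independent samples from $\mu(\cdot\mid\Omega_i)$ fail the last requirement with probability below $1/(t+2)$. At step $a$, keep only the values after which the conditional failure probability is at most $(a+1)/(t+2)$. This eliminates failure and multiplies each kernel by at most $t+2$. Now apply Lemma 8, with all prefixes marked, to the vertices of $W$ in order, so as to impose the types. By (W3), this succeeds for all groups with probability $1-o(1)$.

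Fix $W$ satisfying (W4) for which it succeeds with probability $1-o(1)$ over the labels and owners. Sample the groups, fine positions and masks independently from these laws.

### 4.4 The distribution of the core

Let $\mu'$ be $\mu$ conditioned on being $W$-typical. Independently of the random choices in §4.3, sample $x_1,\dots,x_L$ from $\mu'$. Let $\mu_j$ be $\mu$ conditioned on having the same cell and the same neighbours in $W$ as $x_j$. Then $\mathbb E\mu_j=\mu'$. Put
$$Y=\Big\{v\in\operatorname{supp}\mu:\ \Big|\frac1L\sum_j\mu_j(N(v))-\mu'(N(v))\Big|\le\varepsilon\Big\}.$$
A fixed $v\in\operatorname{supp}\mu$ lies outside $Y$ with probability $e^{-\Omega(\varepsilon^2L)}$, even if one $x_j$ is given. As $L$ is large, the following holds with probability at least $0.9$.

**(i)** We have $\mu(Y)\ge1/2$ and $\mu_j(Y)\ge1-\varepsilon$ for every $j$. All but an $\varepsilon$ fraction of $W$ lies in $Y$. Each cell contains at most $2\varepsilon L$ of the $x_j$.

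The *profile* of an edge records its layer and the adjacency of each end to each later layer and to each $x_j$. Its *kind* is its profile together with its label. There are boundedly many kinds.

Let $\mathcal A$ be the set of patterns $\pi$ on $W$ with $\mu(Y\mid\pi)\ge1/4$. Under (i), it has $\mu$-probability at least $1/3$. By (W2) and Lemma 4, $\mathcal A$ shatters a set $I\subseteq W$ that contains both ends of a $\rho^2$ fraction of the edges of each profile, up to $o(\ell)$ edges. Choose $I$ as a function of $x_1,\dots,x_L$ alone.

Call an edge *usable* if both its ends are $W$-typical and lie in $I\cap Y$, and its kind contains at least $\ell^{0.9}$ such edges. There are $\Omega(\gamma^4\ell)$ usable edges. With probability at least $3/4$, (i) and the following all hold.

**(ii)** Each colour lies in a $p\pm2\varepsilon$ fraction of the labels of usable edges. In each kind, at most a ninth of the usable edges are private.

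**(iii)** Call a position $z$ *sound* if its sampled vertex is in $Y$ and it has at least $2B(z)$ usable private edges. Call a block sound if all its positions are. Then all masks are sound. So are at least half of the fine blocks in each of the two cells, and all but an $\varepsilon$ fraction of the coarse blocks.

**(iv)** For each group and each $j$, the vertices violating (2) have $\mu_j$-mass at most $\ell^{-2}$.

Here (ii) follows from Chernoff's bound and (iv) from Markov's inequality. For (iii), note that the sampled vertices are independent of $Y$. Given the labels, the number of usable private edges of $z$ is binomial. Its mean is $\Omega(\gamma^{-3})$ for a coarse position, is $\Omega(\gamma^4h/(mm_1))$ for a fine position, and tends to infinity for a mask. Chernoff's and Markov's inequalities give (iii).

Fix the labels, owners and $x_j$ so that (i) and (ii) hold, and (iii) and (iv) hold with conditional probability at least $1/2$. Among the outcomes satisfying (iii) and (iv), fix the likeliest set of positions whose vertices lie outside $Y$. Condition on this set and on (iv). The conditioning event has probability $n^{-O(\gamma^7)}$. It is an intersection of events concerning single groups, fine positions or masks, so these remain independent. Delete the unsound blocks.

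The *core* $X$ consists of $\lceil K\ell/L\rceil$ independent samples from each $\mu_j(\cdot\mid Y)$. Let $k=|X|$. Each cell contains at most $\gamma\ell$ core vertices.

### 4.5 Switches

Add $\lfloor\gamma^{17}\ell\rfloor$ *auxiliary* positions, each of allowance $m^2$, and one further position, the *hub*. Their types are chosen below. Let $Z$ be the set of all positions now present.

The absorber $W^*$ is a set of *slots*, each occupied by an end of a usable edge. We use the following three devices, on disjoint sets of edges.

* A *unit switch* for $z$ is one slot. It is occupied either by the first end of an edge private to $z$, or by the first end of a non-private edge of the same kind. The hub will be adjacent to the second option only. For an auxiliary $z$, we take two non-private edges of the same kind and declare one of them private to $z$.
* A *double switch* uses three non-private edges $e_1,e_2,e_3$ of the same kind and has two slots. They are occupied either by the two ends of $e_1$, or by the first end of $e_2$ and the second end of $e_3$. The hub will be adjacent to the latter two vertices only.
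* A *filler* is one slot, occupied by the first end of a non-private edge.

Give each $z$ other than the hub $2B(z)$ unit switches, and make $2m^2$ double switches. In each of these collections, set half of the switches each way by default. This is $O(\gamma^5\ell)$ switches in all. Distribute the auxiliary switches proportionally among the kinds. By (ii), we can add fillers until the number of slots of each kind is a quarter of its number of usable edges, rounded down.

The number of slots of each profile is then $\rho^2/4$ times its number of edges, up to a total error $O(\varepsilon\ell)$. By $W$-typicality and (ii), every core vertex, every possible occupant of a slot, and every position from §4.1 has $p|W^*|\pm O(\varepsilon\ell)$ neighbours in $W^*$. Make the hub adjacent to enough fillers that the same holds for it.

Let $d$ be an even integer with
$$|d-p(k+|W^*|+|Z|)|\le1 .$$
The degree of a slot specified so far does not depend on the setting of any switch. Its occupants lie in $Y$, and the colouring is equitable up to $O(\varepsilon\ell)$ deletions. To reach degree $d$, the slot therefore needs to be adjacent to a further $p\pm O(\gamma^5)$ fraction of the auxiliary positions.

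Assign exactly these further neighbours, the same ones to both possible occupants. For the $O(\gamma^{15}\ell)$ slots of auxiliary switches, choose them arbitrarily but avoid the position that the switch belongs to. For the other slots, take consecutive intervals in a cyclic order of the auxiliary positions. Then
$$\deg(z,W^*)=p|W^*|\pm O(\gamma^9\ell)\qquad\text{for every }z\in Z.\tag{3}$$

Since $\mathcal A$ shatters $I$, each newly prescribed type is realised by a subset of $Y\cap\Omega_i$ of size at least $n^{-O(\gamma^4)}|\Omega_i|$, for some $i$. Sample each auxiliary position, and the hub, independently and uniformly from such a set.

We have arranged the following, provided that all chosen vertices are distinct and have their prescribed types.

> **(S)** Every slot has degree exactly $d$. Toggling a unit switch for $z$ changes the degree of $z$ by $\pm1$ and that of the hub by $\mp1$. Toggling a double switch changes the degree of the hub by $\pm2$. No other degree changes.

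Let $Q$ be the joint law of $X$ and the vertices in $Z$. Let $Q_0$ be the corresponding law without the conditioning on (iv) and on the set of positions outside $Y$. Under both laws the contents of different cells are independent, and in each cell $Q\le n^{O(\gamma^7)}Q_0$. Under $Q_0$:

> **(G)** A vertex in $\Omega_i$ has conditional point probabilities at most $n^{O(\gamma^4)}/|\Omega_i|$, given all other vertices except the later ones in its own group, if it has one.

## 5. Parity

**Proposition 11.** There is a law $P$, supported on $\operatorname{supp}Q$, with the following properties.

**(P1)** Fix a cell. Let $\mathcal E$ be an event which, in Case B, does not involve some $m_2$ masks of that cell. If $\mathcal E$ has $Q_0$-probability at most $\zeta$ for every choice of the contents of the other cells, then $P(\mathcal E)\le n^{5\gamma}\zeta$.

**(P2)** With probability $1-o(1)$:

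* the vertices are distinct and lie outside $W$, and each has $pk\pm O(\varepsilon\ell)$ neighbours in $X$;
* every core vertex satisfies (2) for every group, up to the number of deleted positions;
* in Case B, no two of the vertices form a faulty pair, and every core vertex has even degree in $X\cup W^*\cup Z$.

*Proof.* Apart from evenness, (P2) follows by excluding boundedly many events, each of which involves at most two cells and has $Q$-probability $o(1)$. For the degrees into $X$, apply Hoeffding's inequality to the samples from each $\mu_j(\cdot\mid Y)$, and use that all the vertices lie in $Y$. For the other statements use (iv), (G) and (B2). In Case A we can therefore take $P=Q$.

Assume Case B. Let $\omega_i$ be the contents of the cell $\Omega_i$, let $k_i$ be its number of core vertices, and put $\sigma_i=\sum_{v\in\omega_i}F(v)$. This sum lies in a fixed set of size $2^{d_i}$.

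*Step 1: the masks hide the other vertices.* We claim that the sum of $F$ over any $m_2$ masks of the cell has point probabilities at most $n^\gamma2^{-d_i}$. This is trivial if $d_i\le\gamma\ell$. Otherwise suppose it fails, and apply Lemma 5 with $\Lambda=2^{d_i}n^{-3\gamma/4}$ and $\eta=\gamma^2$. Each mask is uniform on a set of relative size $n^{-O(\gamma^4)}$ in the cell, and $m_2$ is large. We obtain a subset of relative size at least $n^{-\gamma^3}$ whose image has affine dimension at most $d_i-\gamma\ell/2$. This contradicts (B3).

Call a value of $\sigma_i$ *common* if it has probability at least $n^{-\gamma}2^{-d_i}$. With probability $1-o(1)$, every $\sigma_i$ is common. Bayes' rule gives:

> $(*)$ Given a common value of $\sigma_i$, the law of $\omega_i$ with any $m_2$ masks omitted is at most $n^{2\gamma}$ times its unconditional law.

*Step 2: the other cells randomise parities.* Let $\mathcal I$ consist of one or two cells. Call a list of at most $2\gamma\ell$ vertices from these cells *balanced* if the vector
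$$\Big(\sum_{i\notin\mathcal I}\sigma_i(x)\Big)_{x\text{ in the list}}$$
is uniformly distributed under $Q$, up to a pointwise factor $1\pm n^{-\gamma}$. We claim that a list drawn independently from the core distributions is balanced with probability at least $1-n^{-1/3}$.

Fix a nonempty sublist, and expose all of it except one vertex $x$. Let $g(y)$ be the sum of $M(x',y)$ over the exposed vertices $x'$. For each core distribution $\nu$ outside $\mathcal I$, one level set of $g$ has $\nu$-mass at least $1/2$. With probability at least $1-n^{-0.4}$, the vertex $x$ splits each such $\nu$ conditioned on that level set. By (B2), we then have
$$\big|\mathbb E_{y\sim\nu}(-1)^{g(y)+M(x,y)}\big|\le1-\rho/2 .$$
There are at least $k/2$ independent core vertices outside $\mathcal I$. So the Fourier coefficient of the vector corresponding to the sublist has modulus at most $(1-\rho/2)^{k/2}\le n^{-3\gamma}$. There are at most $n^{2\gamma}$ sublists, and the claim follows by a union bound and Fourier inversion.

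*Step 3: conditioning.* Let $\mathcal G_i$ be the event that every core vertex $x$ in $\Omega_i$ satisfies
$$\deg(x,\omega_i)+\deg(x,W^*)+\sum_{j\ne i}\sigma_j(x)\equiv0\pmod2 .$$
Write $\sigma=(\sigma_j)_j$ and put $g_i(\sigma)=2^{k_i}Q(\mathcal G_i\mid\sigma)$.

Fix a common value of $\sigma_i$ and take two conditionally independent copies of $\omega_i$. By $(*)$ and Step 2, their $2k_i$ core vertices form a balanced list except with probability $n^{4\gamma-1/3}=o(4^{-k_i})$. Hence the first and second moments of $g_i$, over the other $\sigma_j$, are both $1+o(1)$. It follows that, with probability $1-o(1)$, all $\sigma_i$ are common and all $g_i(\sigma)\ge1/2$.

To sample from $P$, draw $\sigma$ conditioned on this event. Then draw the $\omega_i$ independently from $Q(\cdot\mid\sigma,\mathcal G_i)$. Property (P1) follows from $(*)$, this conditional independence, and the bound $Q(\mathcal G_i\mid\sigma)\ge n^{-\gamma}/2$.

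If $\mathcal E$ involves only two distinct cells $i$ and $j$, then Step 2 gives
$$P(\mathcal E)\le8\cdot2^{k_i+k_j}Q(\mathcal E\cap\mathcal G_i\cap\mathcal G_j)\le16\,Q(\mathcal E)+8n^{2\gamma-1/3}.$$
So the events excluded at the start of the proof still have probability $o(1)$. When there are no faulty pairs, the events $\mathcal G_i$ say exactly that the core degrees are even. ∎

Sample from $P$, and call the sampled vertices of $Z$ the *base vertices*. By (P2) and (1), with probability $1-o(1)$ every core vertex has degree $d\pm O(\gamma^{17}\ell)$.

## 6. Making the core degrees exact

Divide $X$ equitably into $r$ *chunks*. A coarse block of index $a$ *serves* the vertices of chunk $a$ that lie outside its own cell. By (1) and (2), the coarse blocks serving a core vertex $x$ have $(1\pm O(\gamma))S/r$ positions, and their base vertices include $(p\pm O(\gamma))S/r$ neighbours of $x$. Note that $S/r=\gamma^{15}\ell$.

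Also let each core vertex be served by $m$ fine blocks outside its cell, with each fine block serving at most $h$ vertices. In Case A, *designate* for each core vertex one coarse block that serves it, using each block $O(m^8)$ times. Make all these assignments before sampling, and fix an order of the core.

### 6.1 The alternatives to a block

Consider a block with $t$ positions. Put $D=(\log t)^{3/2}$ in Case A and $D=(\log t)^5$ in Case B. Declare two tuples in $\prod V_z$ equivalent if:

* each unserved core vertex has the same degree into both;
* corresponding coordinates have the same degree into the set of unserved core vertices; and
* in Case B, they have the same sum of $F$.

There are at most $n^{D-1}$ classes.

We refine the classes by the density-restoring partition of Göös, Pitassi and Watson [8]. Put $\theta=\beta/(20t^{1/4})$. While the remainder of a class has density at least $n^{-D}$, choose a maximal set $H$ of coordinates, possibly empty, on which some value has frequency at least $n^{\theta|H|}/\prod_{z\in H}|V_z|$ in the remainder. Remove the tuples with this value as one *piece*.

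In that piece, call the positions of $H$ *pinned* and the others *free*. On the free positions, the piece has density at least $n^{-D+\theta|H|}$. In particular $|H|\le D/\theta\le\sqrt t$. By maximality, a set $H'$ of free positions takes any given value with frequency at most $n^{\theta|H'|}/\prod_{z\in H'}|V_z|$.

The tuples in no piece have total density at most $1/n$. Under $Q_0$, the base tuple is independent of $X$, and its law is at most $n^\gamma$ times the uniform law on $\prod V_z$. By (P1), with probability $1-o(1)$ every base tuple lies in a piece. With ties broken in a fixed way, this piece depends only on the base tuple and the unserved core vertices. Its pinned vertices are base vertices.

A *state* of the block is a subfamily of this piece, of relative size at least $n^{-\beta/20}$, obtained by prescribing the adjacency patterns of some vertices to the free positions, and possibly the graph on the free positions. Viewed on the free positions, every state is spread and has density at least $n^{-D-1}$.

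### 6.2 The available degrees

Put $c'=\gamma/h$. With probability $1-o(1)$, the following hold for every block, every vertex $x$ that it serves, and every state defined using only the vertices it serves before $x$. Degrees here are into the whole block.

**(a)** If the block is coarse, $x$ has a pattern giving degree at most $2\sqrt m$ and a pattern giving degree at least $m-2\sqrt m$. Each has frequency at least $(\rho/12)^m$ in the state.

**(b)** In Case B, every pattern of frequency at least $n^{-3\gamma}$ gives a degree of the same parity as the base tuple does.

**(c)** In Case A, if the block is coarse, the patterns of frequency at least $n^{-3c}$ give both parities.

**(d)** If the block is fine, and $q$ is $4$ or an odd prime at most $m$, then the patterns of frequency at least $n^{-3c'}$ give at least two residues modulo $q$.

To prove this, note that there are at most $n^\gamma$ such states and that none of them depends on $x$ or on the masks. By (G) and (P1), it suffices to show that, for each state, the bad choices of $x$ form at most an $n^{-C\gamma}$ fraction of its cell, for a sufficiently large $C=O(1)$.

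For (a), this is Lemma 9(1). For (b), all members of the state have the same sum of $F$, and the base tuple has no faulty pair with $x$. So a member of the wrong parity has a faulty pair with $x$. By (B2) and Markov's inequality, the bad fraction is at most $tn^{3\gamma-c/3}$, and $c=m\gamma$.

For (c), apply Lemma 7 with $q=2$ to the set of bad $x$ in $\Omega$ outside the block's cell. We have $4(D+1)\le R$, and the resulting set $B$ has size at least $n^{-\delta}|\Omega|$. By the definition of Case A, there are fewer than $n^{-\delta}|\Omega|$ bad vertices.

For (d), Lemma 7 gives $|B|\ge n^{1-\beta/2}$, because $m_1$ is large in terms of $m$. By Lemma 6, there are fewer than $n^{1-\beta/2}$ bad vertices for each $q$.

### 6.3 The correction

Process the core vertices in order. For the current vertex $x$, we choose one of the patterns above in each block serving $x$, so that $x$ gets degree exactly $d$. We then restrict the states to those patterns. Patterns from (c) are used only in the designated block. Blocks not serving $x$ contribute the same degree as their base tuples.

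Put $B'=mm_1+2m$. By (a) and the pigeonhole principle, we can reserve $2B'$ undesignated coarse blocks in which the high and low degrees differ by the same number $g$, where $1\le g\le m$. Provisionally set half of them high and half low. Make arbitrary provisional choices in the fine blocks and the designated block.

The other coarse blocks need to contribute $(p\pm O(\gamma))S/r$. This lies between their total when all are low and their total when all are high. Changing them one at a time, we bring the degree of $x$ within $m$ of $d$.

Next consider the set of residues modulo $g$ that the $m$ fine blocks can contribute. As these blocks are added one at a time, the set must fail to grow at some step. From then on it is invariant under every difference of two degrees available in the block added at that step. By (d), these differences and $g$ have greatest common divisor $1$ or $2$. So the set of residues is invariant under adding 2.

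In Case B, every choice gives $x$ an even degree, by (b) and (P2). In Case A, use the designated block to make the degree even. As $d$ is even, the fine blocks can now make the degree congruent to $d$ modulo $g$. The remaining error is at most $B'$, and the reserved blocks remove it.

Over the whole process, a fine family shrinks by a factor of at most $n^{3\gamma}$. A coarse family shrinks by a factor of at most $n^{O(m\gamma^8)+O(m^8c)}\le n^{\beta/40}$. So the families remain states throughout.

Now **every choice of tuples from the current states gives every core vertex degree $d$**. Moreover, the degree into $X$ of each position is constant on its state. It differs from that of the base vertex by at most the number of served vertices, so
$$\deg(z,X)=pk\pm O(\gamma^8\ell).\tag{4}$$

## 7. Making the remaining degrees exact

### 7.1 Sources

Choose each fine block uniformly from its state. Define the *sources* to be the following tuples, in this order:

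1. each pinned vertex, each auxiliary vertex and the hub, as tuples of length one, in a fixed order of the positions that respects the order within groups;
2. the tuple of masks of each cell;
3. the free part of each fine block.

The sources contain $O(S/\sqrt m)$ vertices. The rest of $Z$ consists of the free coarse positions, whose number is $S'=(1-O(m^{-1/2}))S$.

Restrict each coarse state to the most popular choice of the graph on its free positions and of their adjacencies to the pinned vertices of its own group. A coarse block is *eligible* for a source unless the source is a pinned vertex of the same group.

We claim that, with probability $1-o(1)$, every source controls every state of every eligible coarse block that is defined using served core vertices, base vertices of the block's group, and earlier sources. The control parameters are $(0,1)$ for single vertices, $(m_2,(m-1)m_2)$ for masks, and $((\log t)^7,t^{1/4})$ for a free part of length $t$.

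There are at most $n^\gamma$ such states. For single vertices, allow all earlier base vertices in the definition of the states, and use Lemma 9(1), (G) and (P1). For the masks of a cell, consider each ordering of them, and apply the same argument to all but the last $m_2$. Property (P1) applies because those last masks are not involved. For fine blocks, use Lemma 9(2).

Fix an outcome with all the properties established so far. By spreadness, we may also require every newly sampled vertex, here and below, to differ from all other chosen vertices.

### 7.2 Moves

Keep the switches in their default settings. The *demand* $u_z$ of a position is $d$ minus the number of its neighbours determined so far. By (3) and (4), every position currently has
$$u_z=pS'\pm O(S/\sqrt m).\tag{5}$$

Let $y$ be a $t$-tuple that controls a coarse state with $t'$ free positions, with one of the three sets of parameters above. Let $\tau=(p\pm O(m^{-1/2}))tt'$. A *move with target $\tau$* is the following operation.

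Let $s$ and $s'$ be the sign vectors of the demands on the two sides, and let $\eta=\rho/10$. Form the matrix with entries
$$\frac{\tau}{tt'}+\eta(s_a+s'_b)\in[0,1].$$
By integrality of flows, round it to a zero-one matrix, changing each row sum, each column sum and the total by at most 1. Prescribe this matrix. On each side, protect the positions with the largest and the smallest demands, in equal numbers and as many as allowed. Restrict the state as in the definition of control, and update the demands.

A move has three properties.

* It creates $\tau\pm O(t\sqrt m)$ edges. The implied constant does not depend on $\tau$.
* It changes the demands of $y$ by a step of Lemma 10.
* If $y$ is the free part of a coarse block, it also changes the demands on the other side by a step of Lemma 10.

All restrictions in this section together shrink a coarse family by a factor of at most $2^{O(m|Z|)}=n^{O(m\gamma^7)}$. So the families remain states.

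### 7.3 Balancing the sources

Process the sources in order. Each makes one move with every eligible coarse block. Divide its total demand among these moves in proportion to the numbers of free positions, and adjust each target to cancel the error accumulated so far. By (5), these targets are admissible.

A source of length $t$ ends with total demand $O(t\sqrt m)$. Its initial range is $O(S/\sqrt m)$ and it makes $\Omega(S/m)$ moves, so by Lemma 10 its final range is $O(m\log2t)$. Thus every source vertex $z$ other than the hub ends with $|u_z|\le B(z)$.

The final demands of all source vertices sum to $O(S)$. The free coarse positions still satisfy (5).

### 7.4 Balancing the coarse blocks

Number the coarse blocks $1,\dots,b$, and let $t_i$ be the number of free positions in block $i$. Share the sum of the sources' final demands equally among the free positions; each share is $O(1)$. Let $R_i$ be the total demand of the free positions of block $i$, including these shares. Then $R_i/t_i=pS'\pm O(S/\sqrt m)$.

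There are real numbers $x_{ij}=x_{ji}=(p\pm O(m^{-1/2}))t_it_j$ with $\sum_{j\ne i}x_{ij}=R_i$ for all $i$. Indeed, take $x_{ij}=t_it_j(\vartheta_i+\vartheta_j)$, where
$$\vartheta_i=\frac{R_i/t_i-\Theta}{S'-2t_i}$$
and $\Theta$ solves the linear equation $\Theta=\sum_it_i\vartheta_i$. This gives $\vartheta_i=p/2\pm O(m^{-1/2})$.

For $i=1,\dots,b$ in turn, choose block $i$ from its current state so that its free part controls the current states of all later blocks. Lemma 9(2) allows this. Then make one move with each of the blocks $j=i+1,\dots,b$, in order.

We choose the targets so that errors do not accumulate. Let $e_{ij}$ be the number of edges created by the move $(i,j)$, minus $x_{ij}$. Put
$$C(i,j)=\sum_{i'\le i,\ j'\le j,\ i'<j'}e_{i'j'} .$$
For the move $(i,j)$ use the target
$$\tau=x_{ij}-C(i-1,j)-C(i,j-1)+C(i-1,j-1).$$
Then $C(i,j)$ equals the error of this single move. Also $C(i,j)=C(j-1,j)$ for $i\ge j$. By induction, every $C(i,j)$ is $O(m^{3/2})$ and every target is admissible.

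The number of edges created at block $i$ differs from $R_i$ by
$$C(i,b)-C(i-1,b)+C(b,i)-C(b,i-1)=O(m^{3/2}).$$
Each block takes part in $b-1=\Omega(S/m)$ moves, so by Lemma 10 its final range is $O(m\log m)$. Hence every free coarse position ends with $|u_z|\le m^2$. The sum of the final demands over all of $Z$ is $-C(b,b)$, which has absolute value at most $m^2$.

### 7.5 Absorption

All vertices have now been chosen, and every vertex of $X\cup W^*$ has degree $d$. Each $z\in Z$ other than the hub has degree within $B(z)$ of $d$. By (S), its unit switches make its degree exactly $d$.

These toggles preserve the sum of the degrees, so the hub now has degree within $m^2$ of $d$. Every other vertex has the even degree $d$, so the hub's degree is even too. The double switches make it equal to $d$.

Thus $X\cup W^*\cup Z$ induces a $d$-regular graph on at least $K\log n$ vertices. This proves Theorem 2, and with it Theorem 1. ∎
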